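\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\sX}{{\mathcal X}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\fm}{{\mathfrak m}}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}

\title[Nondeformability of complete intersections]{Global nondeformability of smooth complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a smooth complete intersection of dimension at least three. We study the compact complex manifolds, K\"ahler or not, that are limits of copies of $Y$. Siu and Hwang showed that the only such limit is $Y$ itself when $Y$ is a projective space or a quadric. We prove this for every multidegree. We also prove that, in every dimension at least three, smooth cubic hypersurfaces and smooth intersections of two quadrics each form a full deformation class of compact complex manifolds.
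\end{abstract}

\maketitle

\section{Introduction}

All manifolds in this paper are complex and connected, and none is assumed to be K\"ahler. We write $\Delta$ for a disc centered at $0\in\C$, with coordinate $t$.

\begin{definition}
A {\em smooth family} is a proper holomorphic submersion $\pi:\sX\to\Delta$ with connected fibers $X_t=\pi^{-1}(t)$. A compact manifold $Y$ is {\em globally nondeformable} if every smooth family with $X_t\cong Y$ for all $t\neq0$ has $X_0\cong Y$. {\em Deformation equivalence} is the equivalence relation generated by being fibers of one smooth family.
\end{definition}

The problem of deciding which manifolds are globally nondeformable goes back to Kodaira and Spencer \cite{KS}, who raised it for $\BP^n$; see Question 1.1 of \cite{Li} or of \cite{RW} for its general form. Siu \cite{Si} solved it for $\BP^n$, and Hwang \cite{Hw95} for quadrics of dimension at least three. Hwang and Mok \cite{HM} treated irreducible Hermitian symmetric spaces under a K\"ahler hypothesis. Recently Li \cite[Theorem 1.2]{Li} proved that Moishezon manifolds of nonnegative Kodaira dimension are globally nondeformable, and Rao and Wang \cite{RW} proved the corresponding statement for non-ruled manifolds in families with K\"ahler fibers. The arguments of \cite{Li} and \cite{RW} rest on the ruledness of exceptional divisors, and they leave the case of Fano complete intersections open. Fano manifolds can indeed jump, even with Picard number 1: Pasquier and Perrin \cite{PP} found a smooth degeneration of the variety of lines on the five-dimensional quadric.

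We settle the problem for complete intersections.

\begin{theorem}\label{t.main}
Every smooth complete intersection $Y\subset\BP^N$ of dimension at least three is globally nondeformable.
\end{theorem}

The new case is that of Fano complete intersections. Our proof applies whenever the canonical bundle of $Y$ is nontrivial, including the cases of Siu and Hwang; when it is trivial we quote Li's theorem. The bound on the dimension is needed, because a quadric surface degenerates to the second Hirzebruch surface.

For two multidegrees we can let the general fiber vary.

\begin{theorem}\label{t.cubic}
Let $\pi:\sX\to\Delta$ be a smooth family with fibers of dimension at least three. If $X_t$ is a cubic hypersurface for every $t\ne0$, then so is $X_0$. The same holds for complete intersections of two quadrics.
\end{theorem}

\begin{corollary}\label{c.class}
A compact manifold of dimension at least three which is deformation equivalent to a smooth cubic hypersurface (resp. a smooth complete intersection of two quadrics) is itself one.
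\end{corollary}

To deduce the corollary, take a smooth family with one fiber of the given kind. The nearby fibers are of the same kind by \cite{Se}, and their hyperplane bundle extends to a line bundle $L$ on $\sX$, as in the proof of Lemma \ref{l.pic} below. The set of $t$ for which $\pi_*L$ does not embed $X_t$ is a proper analytic subset of $\Delta$, hence discrete. For the other $t$, the image is a cubic hypersurface (resp. a nondegenerate variety of codimension two and degree four, which lies on a pencil of quadrics and so is its base locus). Theorem \ref{t.cubic} takes care of the discrete set.

In dimension three, Theorem \ref{t.cubic} is due to Nakamura \cite{Na} for cubics and to Dorsch \cite{Do} for intersections of two quadrics. It fails for hypersurfaces of composite degree, by examples of Mori \cite{Mo}; for instance, quartics degenerate to double covers of a quadric. Mori asked whether smooth limits of hypersurfaces of prime degree and dimension at least three are hypersurfaces (see \cite{DS}). Theorem \ref{t.cubic} answers this in degree three with no projectivity assumption.

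The difficulty in both theorems is that $X_0$ is only known to be Moishezon, so the limit of the hyperplane bundle might be negative on some curves. We rescale the formal neighborhood of $X_t$ in $\BP^N$ by a power of $t$, in the spirit of N\'eron's dilatations \cite[Section 3.2]{BLR}, and show that it extends over $X_0$. A suitable translation of $\C^{N+1}$ then has a limit with a radial zero. Linearizing at this zero yields homogeneous coordinates that embed $X_0$. The study of limits of vector fields in this problem is due to Siu and Hwang \cite{Si,Hw95,Hw96}, and the use of derivations of negative degree comes from Mori--Sumihiro \cite{MS} and Wahl \cite{Wa}.

One would like to remove the K\"ahler hypothesis from \cite{HM} in the same way. Our argument does not do this. Lemma \ref{l.lift} depends on the fact that the normal bundle of a complete intersection is a sum of powers of the hyperplane bundle, and so extends to a vector bundle on $\sX$.

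\section{Proof of Theorem \ref{t.main}}

In this section $\pi:\sX\to\Delta$ is a smooth family whose fibers $X_t$, $t\neq0$, are complete intersections of dimension $n\geq3$ and multidegree $(d_1,\dots,d_c)$ in $\BP^N$. Here $N=n+c$, $c\geq0$ and $d_l\geq2$. We assume that $r=N+1-\sum d_l$ is nonzero. We shrink $\Delta$ whenever convenient, and denote by $K$ the fraction field of $\C\{t\}$. A general point of an irreducible space means a point outside a proper analytic subset.

\begin{lemma}\label{l.pic}
There are a line bundle $L$ on $\sX$, restricting to $\sO(1)$ on $X_t$ for $t\ne0$, and an analytic subset $B\subset X_0$ of codimension at least two, with the following properties.
\begin{itemize}
\item[(1)] ${\rm Pic}(X_0)=\Z L$, and nonzero effective divisors on $X_0$ are positive multiples of $L$. In particular, every member of the linear system $|L|$ on $X_0$ is a prime divisor.
\item[(2)] The base locus of $|L|$ lies in $B$. There is a holomorphic map $\mu:X'\to X_0$ from a projective manifold $X'\subset\BP^M$, biholomorphic over $X_0\setminus B$, whose inverse is given there by sections of a power of $L$.
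\item[(3)] If $W\subset X_0$ is an irreducible analytic subset of positive dimension not contained in $B$, then $H^0(W,L^{-i})=0$ for $i>0$. If moreover $W$ is a curve, then $L\cdot W>0$.
\end{itemize}
\end{lemma}

\begin{proof}
By the Lefschetz theorem, $H^2(\sX,\Z)=H^2(X_t,\Z)=\Z\eta$ with $c_1(\sX)=r\eta$. The image of $\eta$ in the vector space $H^2(\sX,\sO)$ is killed by $r$, so $\eta=c_1(L)$ for a line bundle $L$. By semicontinuity $L|_{X_0}$ is big and has at least $N+1$ independent sections. Thus $X_0$ is Moishezon, and it has a smooth projective modification $\mu:X'\to X_0$, which is an isomorphism over the complement of a set $B$ of codimension at least two. Since $X_0$ is simply connected, so is $X'$, and $H^1(X_0,\sO)=H^1(X',\sO)=0$. Together with the bigness of $L$, this gives (1).

Two distinct members of $|L|$ meet in codimension two, so we may add the base locus to $B$. The images of the hyperplane sections of $X'$ belong to some $|jL|$, which gives (2). Finally, by (2), $L^j$ has two non-proportional sections on $W$. This implies (3).
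\end{proof}

Let $U\to\sX$ be the complement of the zero section in $L^{-1}$. We regard a local section of $L^j$ as a function on $U$, homogeneous of degree $j$. All functions on $U$ will be homogeneous, so we can speak of their germs, zeros and poles on $\sX$. Differentials and vector fields on $U$ are always relative to $\Delta$. A {\em chart} is a column $z=(z_0,\dots,z_n)$ of local sections of $L$ such that $z_0$ has no zeros and $t,z_1/z_0,\dots,z_n/z_0$ are coordinates on $\sX$. Then $(t,z)$ are coordinates on $U$. A vector field has {\em degree} $-q$ if it lowers degrees by $q$. Such fields are the sections of a vector bundle on $\sX$, and a section of this bundle over a subspace $T\subset X_0$ is called a vector field {\em along} $T$. We say that a vector field is {\em radial} at $p\in\sX$ if, over $p$, it is nonzero and tangent to the fiber of $U\to\sX$.

\begin{lemma}\label{l.radial}
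Let $T\subset X_0$ be a closed complex subspace, and let $D$ be a vector field of degree $-q\leq-1$ along $T$ which preserves the ideal of $T$. Suppose that $D$ is not tangent to the fiber of $U$ over some point $p\in T\setminus B$. Then $q=1$, and $D$ is radial at some point of $T$.
\end{lemma}

\begin{proof}
Extend $D$ locally near $p$, and let $\hat\psi(\sigma)$ be an integral curve starting over $p$. Its projection $\psi$ to $X_0$ is nonconstant. As $D$ preserves the ideal of $T$, the curve $\psi$ lies in an irreducible component $W$ of $T_{\rm red}$, and $W\not\subset B$. For $f\in H^0(X_0,L^j)$, the $i$-th derivative of $f\circ\hat\psi$ is $(D^if)\circ\hat\psi$, where $D^if\in H^0(T,L^{j-iq})$. By Lemma \ref{l.pic}(3), $f\circ\hat\psi$ is a polynomial in $\sigma$. By Lemma \ref{l.pic}(2), $\psi$ therefore extends to a holomorphic map $\BP^1\to W$. Using a section of $L$ which is nonzero at $p$, we see that $\hat\psi$ extends to a meromorphic section of $\psi^*L^{-1}$. It still satisfies the differential equation, by analytic continuation.

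Take a chart around any point of $\psi(\BP^1)$, and put $g=z_0\circ\hat\psi$ and $y_j=(z_j/z_0)\circ\psi$. The equation reads
$$
g'=g^{1-q}\,(\lambda_0\circ\psi),\qquad y_j'=g^{-q}\,(\lambda_j\circ\psi)\quad(1\leq j\leq n),
$$
with $\lambda_0,\dots,\lambda_n$ holomorphic. The first equation shows that $g$ has no pole at a finite value of $\sigma$. Since $\deg\psi^*L>0$, it has a pole at $\infty$, say of order $e\geq1$. There $g'$ is asymptotic to a nonzero multiple of $\sigma^{e-1}$, while the right side is $O(\sigma^{(1-q)e})$. Hence $e=q=1$ and $\lambda_0(\psi(\infty))\neq0$. Since $y_j'=O(\sigma^{-2})$, we also get $\lambda_j(\psi(\infty))=0$ for $j\geq1$. So $D$ is radial at $\psi(\infty)$.
\end{proof}

\begin{corollary}\label{c.vanish}
A vector field $D$ of degree $-q\leq-2$ along a member $H=\{h=0\}$ of $|L|$ is zero.
\end{corollary}

\begin{proof}
We have $Dh\in H^0(H,L^{1-q})=0$, so $D$ preserves the ideal of $H$. By Lemma \ref{l.radial}, $D$ is tangent to the fibers of $U$. It is thus the product of the Euler field $\sum z_j\,\partial/\partial z_j$ and an element of $H^0(H,L^{-q})=0$.
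\end{proof}

The following conditions are what we need of the embeddings of the nearby fibers. The second alternative in (T2) is used only for Theorem \ref{t.cubic}.

\begin{definition}\label{d.tame}
A {\em presentation} of $\pi$ consists of a column $x=(x_0,\dots,x_N)$ of sections of $L$ on $\sX$, forms $F_l$ of degree $d_l$ with coefficients in $\C\{t\}$, and an integer $k\geq0$, such that $x$ embeds $X_t$ as the smooth complete intersection $F_1=\dots=F_c=0$ for $t\neq0$, and the rows
$$
a_l=t^{-k}\,(\grad F_l)(x),\qquad 1\leq l\leq c,
$$
are holomorphic on $\sX$ and linearly independent at a general point of $X_0$. It is {\em tame} if the following hold.
\begin{itemize}
\item[(T1)] There is a member $H=\{h=0\}$ of $|L|$ such that, whenever $\beta_1,\dots,\beta_c$ are meromorphic on an open subset of $X_0$ and $\sum\beta_la_l$ is holomorphic there, each $h^{d_l-1}\beta_l$ is holomorphic.
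\item[(T2)] Either $k=0$, or else $c=1$, $d_1=3$ and the Hessian matrix $(\Hess F_1)(x)$ has rank at least three at a general point of $X_0$.
\end{itemize}
\end{definition}

\begin{proposition}\label{p.main}
Suppose that $\pi$ has a tame presentation. Then there is $P\in{\rm GL}_{N+1}(K)$ such that $Px$ is holomorphic and embeds $\sX$ in $\BP^N\times\Delta$ as a family of smooth complete intersections of multidegree $(d_1,\dots,d_c)$.
\end{proposition}

We fix a tame presentation until the end of the proof of this proposition. Let $a$ be the matrix with rows $a_l$, so that $a\,dx=0$ and, by Euler's formula, $ax=0$. Let $u=(u_0,\dots,u_N)$ be a column of new variables of degree one. For a multi-index $I$, write $(au)^I=\prod_l(a_lu)^{I_l}$. If $f$ is a form of degree $j$ in $u$ with holomorphic coefficients on an open subset of $\sX$, then
\begin{equation}\label{e.ker}
\sum_i\frac{\partial f}{\partial u_i}\,dx_i=0\quad\Longleftrightarrow\quad f=\sum_{|I|=j}\gamma_I\,(au)^I\ \text{ with $\gamma_I$ holomorphic.}
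\end{equation}
Indeed, off $X_0$ the image of $dx$ is $\ker a$, so the left side says that $f$ is a polynomial in the $a_lu$. Its coefficients $\gamma_I$ are unique and are holomorphic wherever $a$ has rank $c$. This excludes only a subset of codimension at least two in $\sX$, and Hartogs' theorem applies.

The $dx_i$ generate the relative cotangent sheaf of $U$ off $X_0$. By the Nullstellensatz and the compactness of $X_0$, there is a least integer $m\geq0$ such that every point of $X_0$ has a chart on which
\begin{equation}\label{e.alpha}
t^m\,dz=\alpha\,dx
\end{equation}
for some holomorphic $(n+1)\times(N+1)$ matrix $\alpha$. Let $m_0\leq m$ be the least nonnegative integer with this property at a general point of $X_0$. For $b\in\C^{N+1}$, we identify $\alpha b$ with the vector field $\sum_j(\alpha b)_j\,\partial/\partial z_j$ of degree $-1$. By \eqref{e.ker}, two choices $(z,\alpha)$ and $(z',\alpha')$ are related by
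\begin{equation}\label{e.change}
\alpha'=\frac{\partial z'}{\partial z}\,\alpha+\gamma a,\qquad\gamma\text{ holomorphic}.
\end{equation}

Near a general point of $X_0$, number the $x_i$ so that the last $c$ columns of $a$ are independent. Then every $dx_i$ is a holomorphic combination of $dx_0,\dots,dx_n$. So $x_0,\dots,x_n$ are relative coordinates on $U$ off $X_0$, and the vector fields $t^{m_0}\partial/\partial x_i$, $0\leq i\leq n$, are holomorphic across $X_0$. The $i$-th one sends $x$ to $t^{m_0}b_i$, where $b_0,\dots,b_n$ is a holomorphic frame of $\ker a$. It follows that
\begin{equation}\label{e.k}
k\leq m_0.
\end{equation}
For if $k>m_0$, then applying these fields to $a_1$ shows that $t^{m_0-k}(\Hess F_1)(x)\,b_i$ is holomorphic for every $i$. The Hessian then has rank at most one on $X_0$, against (T2).

The next lemma is where (T1) and Corollary \ref{c.vanish} are combined.

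\begin{lemma}\label{l.polar}
Let $j\geq1$. On each member of an open cover of $X_0$, let $w$ be a form of degree $j$ in $u$ whose coefficients are holomorphic vector fields of degree $-j$. Suppose that $w=\sum_{|I|=j}\beta_I(au)^I$ with meromorphic vector fields $\beta_I$, and that on overlaps the fields $\beta_I$ differ by holomorphic ones. If $j\geq2$, all the $\beta_I$ are holomorphic. If $j=1$, each $\beta_l$ is either holomorphic or has a pole of order exactly $d_l-1$ along $H$.
\end{lemma}

\begin{proof}
Outside a subset of codimension at least two in $X_0$, the span of the $a_l$ extends to a subbundle of the trivial bundle. If $\ell_1,\dots,\ell_c$ is a local frame of it, then $w$ is a polynomial in the $\ell_iu$ with holomorphic coefficients. By (T1), each $\ell_i$ is a holomorphic combination of the $h^{1-d_l}a_l$. Hence $\beta_I$ has a pole at most along $H$, of order $e\leq\sum(d_l-1)I_l$.

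Suppose that $e>0$. The restrictions of $h^e\beta_I$ to $H$ glue to a nonzero vector field along $H$. Since $\beta_I$ has degree $-\sum d_lI_l$, this field has degree $e-\sum d_lI_l\leq-j$. By Corollary \ref{c.vanish} its degree is $-1$. So $j=1$ and $e=d_l-1$.
\end{proof}

We now construct the rescaled formal neighborhood. Its functions are represented by their Taylor expansions at $x$ in the direction $t^mu$. For a power series $f$ in $u$ whose coefficients are functions on $U$, put
$$
\nabla f=t^m\,df-\sum_i\frac{\partial f}{\partial u_i}\,dx_i,
$$
where $d$ acts on the coefficients. This is a derivation, and it commutes with the operators $\delta_i=\partial/\partial u_i$. It kills
$$
\tilde x=x+t^mu\qquad\text{and}\qquad\tilde F_l=t^{-m-k}F_l(\tilde x)=a_lu+\cdots.
$$
The coefficients of $\tilde F_l$ are holomorphic by \eqref{e.k}. A homogeneous series $f$ with holomorphic coefficients, considered modulo $(u)^{j+1}$, is called a {\em $j$-lift} of $f|_{u=0}$ if $\nabla f\equiv0$ modulo $(u)^j$. For example, \eqref{e.alpha} says that $z+\alpha u$ is a $1$-lift of $z$.

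Suppose that a chart $z$ has a $j$-lift $\tilde z$. Then any function $\varphi(t,z)$ has the $j$-lift $\varphi(t,\tilde z)$, defined by Taylor expansion. The term of lowest order of a $j$-lift of zero satisfies \eqref{e.ker}. By induction on this order, every $j$-lift has a unique expression
\begin{equation}\label{e.expand}
\sum_{|I|\leq j}\varphi_I(t,\tilde z)\,\tilde F^I
\end{equation}
with $\varphi_I$ holomorphic. The terms with $I\neq0$ are in fact $(j+1)$-lifts, because $\tilde F_l\in(u)$ and $\nabla\tilde F_l=0$. Thus {\em every $j$-lift of zero extends to a $(j+1)$-lift}. Consequently, as soon as $z$ has a $(j+1)$-lift, all $j$-lifts extend.

\begin{lemma}\label{l.lift}
For all $j$, every germ of a $j$-lift at a point of $\sX$ extends to a $(j+1)$-lift.
\end{lemma}

\begin{proof}
First consider a point off $X_0$ or a general point of $X_0$. After renumbering, $\theta_i=t^m\partial/\partial x_i$, $0\leq i\leq n$, are commuting holomorphic vector fields there, and $t^mdf=\sum\theta_i(f)\,dx_i$. Hence $\exp(\sum_{i\leq n}u_i\theta_i)z$ is a lift of $z$ to all orders, and the lemma holds at such points.

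It remains to show that every point of $X_0$ has a chart with a $j$-lift, for each $j$. This holds for $j=1$. Assume it for some $j\geq1$. Extending a $j$-lift $\tilde z$ by a term of degree $j+1$ in $u$ amounts to solving an $\sO_\sX$-linear equation, which is locally solvable off $X_0$. By the Nullstellensatz and compactness, there is a least integer $e\geq0$ such that every point of $X_0$ has a chart $z$, a $j$-lift $\tilde z$, and a holomorphic column $w$ of forms of degree $j+1$ in $u$ with
$$
\nabla(\tilde z+t^{-e}w)\equiv0\pmod{(u)^{j+1}}.
$$
Suppose that $e>0$.

Let $(z',\tilde z',w')$ be a second triple of this kind, with $z'=\varphi(t,z)$. Modulo $(u)^{j+2}$ we have
$$
\varphi(t,\tilde z+t^{-e}w)\equiv\varphi(t,\tilde z)+t^{-e}\frac{\partial z'}{\partial z}\,w.
$$
Subtract this from $\tilde z'+t^{-e}w'$, and subtract also a $(j+1)$-lift extending $\tilde z'-\varphi(t,\tilde z)$, which is a $j$-lift of zero. What remains is a column of forms of degree $j+1$, killed by $\sum dx_i\,\partial/\partial u_i$. Multiplying by $t^e$ and using \eqref{e.ker}, we obtain
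$$
w'-\frac{\partial z'}{\partial z}\,w\equiv\sum_{|I|=j+1}\gamma_I(au)^I\pmod t
$$
with $\gamma_I$ holomorphic. Near a general point of $X_0$ we may take $w'=0$. Therefore the restrictions to $X_0$ of the expressions $\sum_iw_i\,\partial/\partial z_i$ satisfy the hypotheses of Lemma \ref{l.polar} in degree $j+1\geq2$. So $w|_{X_0}=\sum\beta_I(au)^I$ with $\beta_I$ holomorphic. Extend the $\beta_I$ locally to $\sX$. By \eqref{e.ker} we may replace $w$ by $w-\sum\beta_I(au)^I$, which is divisible by $t$. This contradicts the minimality of $e$.
\end{proof}

\begin{lemma}\label{l.point}
If $m>0$, there are $b\in\C^{N+1}$ and $o\in X_0$ such that $ab$ vanishes at $o$ and $\alpha b$ is radial at $o$.
\end{lemma}

\begin{proof}
For $b\in\C^{N+1}$ put $\delta_b=\sum b_i\delta_i$. Let $T_b\subset X_0$ be the subspace defined by the functions
$$
(\delta_b^i\tilde F_l)|_{u=0}=t^{(i-1)m-k}(\partial_b^iF_l)(x),\qquad i\geq1.
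$$
Thus $T_b$ is given by $ab=0$ if $k<m$. If $k=m$, we are in the second case of (T2), and there is one more equation, $(\partial_b^2F_1)(x)=0$. By \eqref{e.change}, the fields $\alpha b$ glue to a vector field $D_b$ along $T_b$. For any $1$-lift $f=f_0+f_1u$ we have $f_1\,dx=t^mdf_0=(\partial f_0/\partial z)\,\alpha\,dx$. Hence, by \eqref{e.ker},
\begin{equation}\label{e.D}
D_b(f|_{u=0})=(\delta_bf)|_{u=0}\quad\text{on }T_b.
\end{equation}
Taking $f=\delta_b^i\tilde F_l$, we see that $D_b$ preserves the ideal of $T_b$. It now suffices to find $b$ and $p\in T_b\setminus B$ with $D_b(p)\neq0$: either $D_b$ is radial at $p$, or Lemma \ref{l.radial} applies. By \eqref{e.k} there are three cases.

Suppose that $k<m_0=m$. If $\alpha$ vanished on $\ker a$ at a general point of $X_0$, we would have $\alpha\equiv\gamma a$ modulo $t$ near such a point, with $\gamma$ holomorphic. Then $(\alpha-\gamma a)/t$ would contradict the minimality of $m_0$. So there are $p\in X_0\setminus B$ and $b\in\ker a(p)$ with $\alpha(p)b\ne0$, as required.

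Suppose that $k=m_0=m$. Let $p\in X_0$ be general, and let $Q$ be the quadratic form $(\Hess F_1)(x)$ at $p$. It has rank at least three, so the image of the hyperplane $\ker a(p)$ modulo the radical of $Q$ has dimension at least two. Hence $\ker a(p)$ contains an isotropic vector $b$ outside the radical. Then $p\in T_b$. By \eqref{e.D} with $f=\delta_i\tilde F_1$, the derivative of $a_1$ along $D_b$ at $p$ is $Q(b,\cdot)\neq0$.

Suppose finally that $m_0<m$. Near a general point of $X_0$ one may choose $\alpha$ divisible by $t$. By \eqref{e.change}, $\alpha|_{X_0}=\sum\beta_la_l$ on every chart, and Lemma \ref{l.polar} applies to $w=\alpha u$. If all the $\beta_l$ were holomorphic, we could lower $m$ as in the first case. So some $\beta_l$ has a pole of order exactly $d_l-1$ along $H$. Assume that $\alpha$ vanishes on $\ker a$ at a general point of $H$. Near such a point of $X_0$ we can then write $\alpha=\sum\gamma_la_l+h\alpha_1$ with $\gamma_l$ and $\alpha_1$ holomorphic. Condition (T1), applied to $\alpha_1=\sum h^{-1}(\beta_l-\gamma_l)a_l$, shows that every $h^{d_l-2}\beta_l$ is holomorphic, a contradiction. Hence there are $p\in H\setminus B$ and $b\in\ker a(p)$ with $\alpha(p)b\neq0$. Since $k<m$, we have $p\in T_b$.
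\end{proof}

The last ingredient is a formal linearization, obtained from the Jordan decomposition as in the theorem of Poincar\'e and Dulac. Let $R_0=\C[[t,v_1,\dots,v_N]]$, with maximal ideal $\fm$, and let $R=R_0[g,g^{-1}]$, graded by $\deg g=1$. We call $S_0,\dots,S_N\in gR_0$ a {\em coordinate system} if $S_0$ is a unit of $R$ and $t,S_1/S_0,\dots,S_N/S_0$ generate $\fm$.

\begin{lemma}\label{l.linear}
Let $\tilde x_0,\dots,\tilde x_N\in gR_0$, and let $\delta_0,\dots,\delta_N$ be $\C[[t]]$-linear derivations of $R$ of degree $-1$ such that the matrix $(\delta_i\tilde x_j)$ is $t^m$ times the identity. Suppose that for some $b\in\C^{N+1}$ the derivation $\delta_b=\sum b_i\delta_i$ satisfies $g\,\delta_b(\fm)\subset\fm$ and $\delta_bg\notin\fm$. Then $P\tilde x$ is a coordinate system for some $P\in{\rm GL}_{N+1}(K)$.
\end{lemma}

\begin{proof}
After a constant linear change we may assume that $\delta_b=\delta_0$. Put $\lambda=\delta_0g$, $\xi_j=\tilde x_j/g$ and $E=-\lambda^{-1}g\,\delta_0$. Then $E$ is a derivation of $R_0$ which preserves $\fm$, and
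\begin{equation}\label{e.E}
Et=0,\qquad E\xi_0=\xi_0-t^m\lambda^{-1},\qquad E\xi_j=\xi_j\quad(1\leq j\leq N).
\end{equation}
The semisimple parts of $E$ on the algebras $R_0/\fm^i$ define a derivation $E_s$ of $R_0$. We have $E_st=0$, and we may choose the $v_i$ so that $E_sv_i=\rho_iv_i$ with $\rho_i\in\C$. For $j\geq1$ we have $E_s\xi_j=\xi_j$, so $\xi_j$ involves only monomials $t^ev^J$ with $\sum\rho_iJ_i=1$. In particular,
$$
\xi:=(\xi_1,\dots,\xi_N)\equiv Av\pmod{(v)^2}
$$
for a matrix $A$ over $\C[[t]]$, whose $i$-th column is zero unless $\rho_i=1$.

Now $g\,\delta_i\xi_j=\delta_i\tilde x_j-(\delta_ig)\xi_j$. Reducing modulo $(v)$ for $1\leq i,j\leq N$, we find that $A$ times a matrix over $\C[[t]]$ equals $t^m$ times the identity. Thus $\det A\neq0$, and all $\rho_i$ equal $1$. It follows that $\xi=Av$ exactly, and then that $Ev=v$.

Let $\xi_0^{(i)}$ be the part of $\xi_0$ of degree $i$ in $v$. By \eqref{e.E}, $\sum_i(1-i)\xi_0^{(i)}=t^m\lambda^{-1}$. Hence $\xi_0-\xi_0^{(1)}$ is $t^m$ times a unit. So
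$$
t^{-m}g\,(\xi_0-\xi_0^{(1)}),\ gv_1,\ \dots,\ gv_N
$$
is a coordinate system, and it has the form $P\tilde x$ with $P\in{\rm GL}_{N+1}(\C((t)))$. Truncating the entries of $P$ at a high order keeps $P$ invertible and changes $P\tilde x$ only by multiples of $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.main}]
Let $\Psi$ be the square matrix formed by the rows of $\alpha$ and of $a$. It is invertible off $X_0$, because there $\ker a$ is the image of $dx$, on which $\alpha$ is injective. We claim that there is $C\in{\rm GL}_{N+1}(K)$ such that
\begin{itemize}
\item[(i)] $\Psi C$ is holomorphic and invertible at some point of $X_0$; and
\item[(ii)] the forms $G_l(S)=t^{-m-k}F_l(t^mCS)$ have coefficients in $\C\{t\}$.
\end{itemize}

If $m=0$, then $k=0$ and we take $C=1$. In this case \eqref{e.alpha} and \eqref{e.ker} give $(\partial x/\partial z)\alpha-1=\gamma a$ with $\gamma$ holomorphic, so $\Psi$ has a holomorphic inverse.

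If $m>0$, take $b$ and $o$ from Lemma \ref{l.point}, and a chart $z$ with $z_1,\dots,z_n$ vanishing at $o$. By Lemma \ref{l.lift}, $z+\alpha u$ extends to a power series $\tilde z$, whose coefficients are germs at $o$, with $\nabla\tilde z=0$. Put $g=\tilde z_0$. By \eqref{e.expand}, the homogeneous series at $o$ killed by $\nabla$ generate a graded ring isomorphic to
$$
\sO_{\sX,o}[[\tilde F_1/g^{d_1},\dots,\tilde F_c/g^{d_c}]][g,g^{-1}].
$$
It contains the $\tilde x_i$ and is stable under the $\delta_i$. Completing its part of degree zero, we obtain a ring $R$ as in Lemma \ref{l.linear}, with
$$
v=(\tilde z_1/g,\dots,\tilde z_n/g,\ \tilde F_1/g^{d_1},\dots,\tilde F_c/g^{d_c}).
$$
The $\delta_i$ extend to $R$ by continuity. Setting $u=0$ identifies $R/(\tilde F_1,\dots,\tilde F_c)$ with $\widehat{\sO}_{\sX,o}[z_0,z_0^{-1}]$, and sends $\delta_b\tilde z$ to $\alpha b$ and $\delta_b\tilde F_l$ to $a_lb$. So the conclusion of Lemma \ref{l.point} says exactly that $g\,\delta_b(\fm)\subset\fm$ and $\delta_bg\notin\fm$.

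Lemma \ref{l.linear} gives a coordinate system $S=P\tilde x$. Put $C=t^{-m}P^{-1}$. The derivations $\sum_jC_{ji}\delta_j$ are dual to the $S_i$, so they are the partial derivatives $\partial/\partial S_i$ of $R$. The Jacobian matrix of $(\tilde z,\tilde F)$ with respect to $S$ is invertible over $R$, and at $u=0$ it becomes $\Psi C$. This proves (i), since a meromorphic germ which lies in $\widehat{\sO}_{\sX,o}$ is holomorphic. Moreover $G_l(S)=\tilde F_l\in R$. Its partial derivatives of order $d_l$ lie in $R$, which proves (ii).

By \eqref{e.change}, the local matrices $\Psi$ differ by holomorphic invertible factors on the left. They thus define a map from the trivial bundle to a vector bundle on $\sX$, and $\Psi C$ is a meromorphic bundle map which is an isomorphism off $X_0$. Since $X_0$ is an irreducible divisor, (i) implies that $\Psi C$ is holomorphic and invertible everywhere.

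Put $s=t^{-m}C^{-1}x$. Contracting \eqref{e.alpha} with the Euler field gives $\alpha x=t^mz$. Therefore
$$
\Psi C\,s=(z,0),\qquad dz=\alpha C\,ds,\qquad(\grad G_l)(s)=a_lC.
$$
The first equality shows that $s$ is holomorphic and nowhere zero. The second shows that it immerses $X_0$ in $\BP^N$. By the third, the scheme $Z\subset\BP^N$ defined by the $G_l$ at $t=0$ is smooth of dimension $n$ along $s(X_0)$. So $s(X_0)$ is open and closed in $Z$. Being defined by fewer than $N$ equations, $Z$ is connected. Hence $Z=s(X_0)$ is a smooth complete intersection. It is simply connected, so the \'etale map $X_0\to Z$ is an isomorphism.
\end{proof}

To identify the central fiber we use the separatedness of the moduli of smooth complete intersections, in the following form \cite[Th\'eor\`eme 2.1 and Lemme 2.2]{Be}.

\begin{theorem}[Benoist]\label{t.Be}
Let $Z,Z'\subset\BP^N_{\C\{t\}}$ be flat families of smooth complete intersections of the same multidegree, with $1\leq c\leq N-1$, other than quadric hypersurfaces. Any element of ${\rm PGL}_{N+1}(K)$ carrying the generic fiber of $Z$ to that of $Z'$ lies in ${\rm PGL}_{N+1}(\C\{t\})$ and carries $Z$ to $Z'$.
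\end{theorem}

\begin{proof}[Proof of Theorem \ref{t.main}]
We may assume that $Y$ is defined by forms $F_1,\dots,F_c$ of degrees at least two. If its canonical bundle is trivial, the result is contained in \cite[Theorem 1.2]{Li}. So let $r\neq0$, and let $\pi$ be a smooth family with $X_t\cong Y$ for $t\neq0$.

Choose a basis $x'$ of $\pi_*L$. For $t\neq0$ it restricts to a basis of $H^0(X_t,L)$, by Grauert's theorem. Written in bases of the $\pi_*L^{d_l}$, the conditions $F_l(Ax')=0$ are polynomial equations over $\C\{t\}$ for a matrix $A$. For each small $t\ne0$ they have a solution in ${\rm GL}_{N+1}(\C)$, since an isomorphism $X_t\cong Y$ preserves the ample generator of the Picard group. By the Nullstellensatz they have an invertible solution over a finite extension of $K$, that is, over some $K(t^{1/i})$. The corresponding base change preserves smoothness and the central fiber, so we may assume that $A\in{\rm GL}_{N+1}(K)$. Multiply $A$ by a power of $t$ so that $x=Ax'$ is holomorphic and not identically zero on $X_0$.

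Take $k=0$. As $Y$ is smooth, $a$ has rank $c$ wherever $x\neq0$, so we have a presentation satisfying (T2). If the zero set of $x$ has codimension at least two in $X_0$, then (T1) holds for any $H$, by Hartogs' theorem. Otherwise, since members of $|L|$ are prime, $x|_{X_0}=h\xi$ for a section $h$ of $L$ and a constant nonzero vector $\xi$ in the cone over $Y$. Then $a_l=h^{d_l-1}(\grad F_l)(\xi)$ on $X_0$, and these constant rows are independent. So (T1) holds again.

By Proposition \ref{p.main}, $\sX$ is a family of smooth complete intersections whose generic fiber is projectively equivalent to $Y$ over $K$. If $Y$ is a projective space or a quadric, this already gives $X_0\cong Y$. In the other cases $X_0\cong Y$ by Theorem \ref{t.Be}.
\end{proof}

\section{Proof of Theorem \ref{t.cubic}}

Here the multidegree is $(3)$ or $(2,2)$, so $r=n-1$ and the previous section applies. Put $d=d_1$. Let $x$ be a basis of $\pi_*L$, and let $F_1,\dots,F_c$ be a basis of the kernel of ${\rm Sym}^d\pi_*L\to\pi_*L^d$. For $t\neq0$ these forms define the image of $X_t$. The kernel is saturated, so their reductions $\bar F_l$ modulo $t$ are linearly independent. The restrictions of $x_0,\dots,x_N$ to $X_0$ are also linearly independent: a combination vanishing on $X_0$ would be divisible by $t$ in $\pi_*L$.

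Call a vector of sections of $L^j$ on $X_0$ {\em primitive} if its entries have no common divisor. By Lemma \ref{l.pic}(1), a nonzero vector of sections of $L^j$ is the product of a section of some $L^i$, $0\leq i\leq j$, and a primitive vector of degree $j-i$. A vector of degree zero is constant.

\begin{lemma}\label{l.hess}
In the cubic case, $(\Hess F_1)(x)$ has rank at least three at a general point of $X_0$.
\end{lemma}

\begin{proof}
Write $F=\bar F_1$. Since $F(x)=0$ on $X_0$ and the $x_i$ are independent there, $F$ is not a product of linear forms. Up to a constant, the Hessian is the matrix of the nonzero quadratic form $Q(u)=\sum x_i(\partial_iF)(u)$.

We first show that $Q$ is not a product of two linear forms with meromorphic coefficients. Otherwise $Q=f\ell_1\ell_2$ with $\ell_1,\ell_2$ primitive. Their product is primitive, so $f$ is holomorphic. The three degrees add up to one, so one factor, say $\ell_1$, has constant coefficients. By the independence of the $x_i$, it divides every $\partial_iF$. Then $\ell_1^2$ divides $F$, which is impossible. In particular $Q$ does not have rank one.

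Suppose that $Q$ has rank two. The matrix of its $2\times2$ minors is symmetric of rank one, so it equals $f\,\omega\otimes\omega$ with $\omega$ primitive, $f$ holomorphic and $\deg f+2\deg\omega=2$. If $f$ is constant, the principal minors are squares. Then $Q$ is a product of two linear forms, which we have excluded. If $\omega$ is constant, the radical of $Q$ is a fixed subspace of codimension two in $\C^{N+1}$. For $b$ in this subspace, the linear forms $\partial_i\partial_bF$ vanish at $x$, hence identically, and so $\partial_bF=0$. Then $F$ is a form in two variables, and is again a product of linear forms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.cubic}]
By Proposition \ref{p.main}, it suffices to complete $x$ and the $F_l$ to a tame presentation. Since $a_lx=0$ and the $x_i$ are independent on $X_0$, no nonzero constant row is a meromorphic combination of the $a_l|_{X_0}$.

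For cubics, let $k$ be the largest integer for which $a_1$ is holomorphic. Write $a_1|_{X_0}=fa'$ with $a'$ primitive. The row $a'$ is not constant, so $\deg f\leq1$, and $f$ divides a nonzero section $h$ of $L$. If $\beta a_1$ is holomorphic, then so is $f\beta$. This gives (T1), and Lemma \ref{l.hess} gives (T2).

For two quadrics, take $k=0$. On $X_0$ the rows $a_1,a_2$ are linearly independent over $\C$, because the $\bar F_l$ and the $x_i$ are. Each is primitive, since it has degree one and is not a multiple of a constant row. Two primitive rows which are proportional at a general point differ by a constant factor, so $a_1\wedge a_2\neq0$ on $X_0$. Write $a_1\wedge a_2=f\omega$ with $\omega$ primitive. If $\omega$ were constant, $a_1$ and $a_2$ would span a constant plane, which is excluded. Hence $\deg f\leq1$, and $f$ divides a nonzero section $h$ of $L$. If $\beta_1a_1+\beta_2a_2$ is holomorphic, taking exterior products with $a_2$ and $a_1$ shows that $f\beta_1$ and $f\beta_2$ are holomorphic. Thus (T1) holds, and the presentation is tame.
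\end{proof}

\begin{thebibliography}{Hw96}

\bibitem[Be]{Be} O. Benoist, S\'eparation et propri\'et\'e de Deligne--Mumford des champs de modules d'intersections compl\`etes lisses. J. Lond. Math. Soc. (2) 87 (2013), 138--156; arXiv:1111.1582.

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, {\em N\'eron models}. Springer, 1990.

\bibitem[DS]{DS} K. DeVleming and D. Stapleton, Smooth limits of plane curves of prime degree and Markov numbers. arXiv:2208.10595.

\bibitem[Do]{Do} T. Dorsch, On global deformations of quartic double solids. arXiv:1402.5740.

\bibitem[Hw95]{Hw95} J.-M. Hwang, Nondeformability of the complex hyperquadric. Invent. Math. 120 (1995), 317--338.

\bibitem[Hw96]{Hw96} J.-M. Hwang, Characterization of the complex projective space by holomorphic vector fields. Math. Z. 221 (1996), 513--519.

\bibitem[HM]{HM} J.-M. Hwang and N. Mok, Rigidity of irreducible Hermitian symmetric spaces of the compact type under K\"ahler deformation. Invent. Math. 131 (1998), 393--418.

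\bibitem[KS]{KS} K. Kodaira and D. C. Spencer, On deformations of complex analytic structures I, II. Ann. of Math. 67 (1958), 328--466.

\bibitem[Li]{Li} M.-L. Li, Nondeformability of Moishezon manifolds with nonnegative Kodaira dimension. arXiv:2609.23538.

\bibitem[Mo]{Mo} S. Mori, On a generalization of complete intersections. J. Math. Kyoto Univ. 15 (1975), 619--646.

\bibitem[MS]{MS} S. Mori and H. Sumihiro, On Hartshorne's conjecture. J. Math. Kyoto Univ. 18 (1978), 523--533.

\bibitem[Na]{Na} I. Nakamura, Moishezon threefolds homeomorphic to a cubic hypersurface in $\BP^4$. J. Algebraic Geom. 5 (1996), 537--569.

\bibitem[PP]{PP} B. Pasquier and N. Perrin, Local rigidity of quasi-regular varieties. Math. Z. 265 (2010), 589--600.

\bibitem[RW]{RW} S. Rao and K. Wang, On biholomorphic and bimeromorphic rigidities of compact complex manifolds. arXiv:2612.32235.

\bibitem[Se]{Se} E. Sernesi, Small deformations of global complete intersections. Boll. Un. Mat. Ital. (4) 12 (1975), 138--146.

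\bibitem[Si]{Si} Y.-T. Siu, Nondeformability of the complex projective space. J. Reine Angew. Math. 399 (1989), 208--219; errata, 431 (1992), 65--74.

\bibitem[Wa]{Wa} J. Wahl, A cohomological characterization of $\BP^n$. Invent. Math. 72 (1983), 315--322.

\end{thebibliography}

\end{document}
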